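\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\def\K{\mathbf{K}}
\def\bL{\mathbf{L}}
\def\Pf{\mathrm{Pf}\,}
\def\rank{\mathrm{rank}\,}
\def\eps{\varepsilon}
\def\Search{{\sf Search}}

\title{A Weighted Linear Matroid Parity Algorithm\\ for Hidden Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Edmonds' problem asks for the maximum rank in a linear space of matrices.
For a space spanned by skew-symmetric matrices of rank two, called lines, it is
the linear matroid parity problem, whose known deterministic algorithms need the
lines as input. For spaces spanned by matrices of rank one, the generators are
not needed. The methods behind this fact, however, compute the noncommutative
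rank, which can exceed the rank in the skew-symmetric case.

We give a deterministic polynomial-time algorithm that finds a matrix of maximum
rank from an arbitrary basis of a space spanned by lines. More generally, it
maximizes the degree of the Pfaffian over such a space of polynomial matrices,
in time polynomial in their size and degree. The lines need only span a subspace
of bounded codimension. The algorithm is a local search, and its correctness
rests on an optimality theorem in which blossoms arise as the clusters of a
maximum spanning tree.
\end{abstract}

\section{Introduction}

Given matrices $A_1,\dots,A_m$, Edmonds' problem~\cite{Edm67} asks for the
maximum rank of a linear combination $\sum_i x_iA_i$. A random combination
attains it with high probability~\cite{Lov79}, whereas a deterministic
polynomial algorithm for the general case would imply circuit lower
bounds~\cite{KI04}. Lov\'asz~\cite{Lov89} singled out two tractable cases. If
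every $A_i$ has rank one, the problem is linear matroid intersection. If every
$A_i$ is skew-symmetric of rank two, it is linear matroid parity.

The answer depends only on the space spanned by the matrices, but the matroid
algorithms depend on its presentation. After a change of basis all the $A_i$ may
have large rank, and recovering generators of low rank amounts to solving a
system of quadratic equations. In the rank-one case this is unnecessary.
Gurvits~\cite{Gur04} solved that case from an arbitrary basis in characteristic
zero, and Ivanyos, Karpinski, Qiao, and Santha~\cite{IKQS15} did so over every
field. Their arguments use the fact that the rank of such a space equals its
noncommutative rank, which is now computable for all spaces~\cite{GGOW20,IQS18}.
Hirai~\cite{Hir19} developed a weighted version of this theory.

The second case is not covered by these methods. The $3\times3$ skew-symmetric
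matrices have rank at most two, while their space has noncommutative rank three.
In general the noncommutative rank gives only the fractional relaxation of
matroid parity, as shown by Oki and Soma~\cite{OS23}. The exact
algorithms~\cite{Lov80,GS86,GI05,Orl08,HI26} all operate on the individual
rank-two generators, called {\em lines}. So does the algorithm of Iwata and
Kobayashi~\cite{IK} for the weighted problem, which computes the degree of the
Pfaffian of a polynomial matrix. From an arbitrary basis, one can approximate the
rank within $1-\epsilon$ by the scheme of Bl\"aser, Jindal, and
Pandey~\cite{BJP18}.

Here we settle the second case, together with its version for polynomial
matrices. Let $A_0,\dots,A_m$ be skew-symmetric matrices of even order $n$ over
$\K[\theta]$, where $\K$ is a field, with entries of degree at most $W$. Put
$$A(x)=A_0+\sum_{i=1}^m x_iA_i .$$
We say that this instance has {\em defect at most $c$} if, for some field
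$\bL\supseteq\K$, the $\bL$-span of $A_1,\dots,A_m$ has a subspace of
codimension at most $c$ spanned by matrices of rank two over $\bL(\theta)$.
Neither $\bL$ nor these matrices are given, and $A_0$ is unrestricted.

\begin{theorem}\label{th:main}
Let $|\K|\ge(n+1)^5$. Given an instance of defect at most $c$ and the number
$c$, a deterministic algorithm finds $x^*\in\K^m$ such that
$\deg_\theta\Pf A(x^*)$ equals $\deg_\theta\Pf A(x)$ for indeterminates $x$.
It uses $(nm)^{O(c+1)}(W+1)^{O(1)}$ arithmetic operations over $\K$.
For $\K=\mathbb{Q}$ and fixed $c$, its bit complexity is polynomial in $W$ and
the input length.
\end{theorem}

A small finite field can first be replaced by an extension of degree
$O(\log n)$. For constant matrices we obtain the following.

\begin{corollary}\label{cor:rank}
Edmonds' problem is solvable in deterministic polynomial time, over $\mathbb Q$
and over finite fields, for spaces of skew-symmetric matrices that are spanned
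by matrices of rank two and are given by an arbitrary basis. The same holds if
the matrices of rank two span only a subspace of bounded codimension.
\end{corollary}

We know of no earlier exact deterministic polynomial algorithm for this class,
even with defect zero. It contains the rank-one case through the map
$B\mapsto\left(\begin{smallmatrix}O&B\\-B^\top&O\end{smallmatrix}\right)$.

The main step is a local-to-global theorem (Theorem~\ref{th:opt}). We attach one
number to each line and one to each pair of lines. If the degree of none of
these numbers, nor that of the Pfaffian, can be raised by changing the
coefficients of two lines, then the Pfaffian has maximum degree. The numbers are
linear forms in a vector that can be computed without the lines, so the
algorithm can make them locally maximal without evaluating any of them.

Local improvement of matrix entries goes back to Geelen~\cite{Gee00} for
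matching and to Geelen and Iwata~\cite{GI05} for matroid parity, both in the
unweighted setting with given generators. These are the closest precursors of
Theorem~\ref{th:opt}. Changing a bounded number of coordinates is the move
of~\cite{BJP18}, and maintaining a basis of a space of evaluations is familiar
from Raz and Shpilka~\cite{RS05}. As in~\cite{IK}, the final bound on a Pfaffian
is an odd-set count. Clusters defined by bottleneck values are also used, for
counting perfect matchings, in~\cite{OAI26}.

Two limitations should be stated. First, the running time is polynomial in $W$
and not in $\log W$. When the lines are given and the weights are large, the
algorithm of~\cite{IK} remains the stronger result. Second, we do not resolve
the two best-known derandomization questions in this area: whether linear
matroid parity is in NC, as bipartite matching now is (see~\cite{KS26}), and
whether its exact-weight version~\cite{CGM92} is in P.

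\section{The Maximum-Degree Pfaffian Problem}
\label{sec:problem}

Skew-symmetric matrices are assumed to have zero diagonal. Let
$\eps_1,\eps_2,\dots$ be the unit vectors. We identify a skew-symmetric matrix
$A$ with the bivector $\sum_{i<j}A_{ij}\,\eps_i\wedge\eps_j$. The matrices of
rank two are then the nonzero bivectors $a\wedge b$. A linear map $T$ acts on
the exterior algebra, and its action on bivectors is congruence. Put
$$\exp A=\sum_{|I|\ \mathrm{even}}\Pf A[I]\;\eps_I ,$$
where $A[I]$ is a principal submatrix and $\eps_I$ is the ordered product of the
$\eps_i$ with $i\in I$. Then
\begin{equation}\label{eq:exp}
\exp(A+B)=\exp A\wedge\exp B,\qquad \exp(a\wedge b)=1+a\wedge b,\qquad
\exp(TA)=T\exp A .
\end{equation}
Indeed, these are polynomial identities with integer coefficients, and over
$\mathbb Q$ they follow from $\exp A=\sum_jA^{\wedge j}/j!$.

To see the connection with matroid parity, take lines $\{a_e,b_e\}$ in $\K^n$
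with nonnegative integer weights $w_e$. By \eqref{eq:exp},
$$\Pf\sum_e x_e\theta^{w_e}\,a_e\wedge b_e
=\sum_{|B|=n/2}\det\bigl(a_e,b_e\bigr)_{e\in B}\,\prod_{e\in B}x_e\theta^{w_e}.$$
The degree of this polynomial in $\theta$ is the maximum weight of a parity
base. Theorem~\ref{th:main} thus computes that weight when, for each $w$, we are
given only a basis of the span of the bivectors of weight $w$.

It is convenient to work in odd order $N=n+1$. For a skew-symmetric matrix $A$
of order $N$, let
$$[v_1,\dots,v_j]_A=\mbox{the coefficient of $\eps_1\wedge\dots\wedge\eps_N$ in
$v_1\wedge\dots\wedge v_j\wedge\exp A$}.$$
This {\em bracket} is multilinear and alternating in the vectors. On distinct
unit vectors it is a principal sub-Pfaffian of $A$, up to sign. If $\det T=1$,
then $[Tv_1,\dots,Tv_j]_{TA}=[v_1,\dots,v_j]_A$.

Given an instance, put $C=nW+1$, $J=\sum_{i=1}^{n/2}\eps_{2i-1}\wedge\eps_{2i}$,
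and $z=\eps_N$. For $x=(x_1,\dots,x_{m+n})$, define the matrix
$$M(x)=J+\theta^CA(x_1,\dots,x_m)+\sum_{i=1}^n x_{m+i}\,\eps_i\wedge z$$
of order $N$.

\begin{lemma}\label{lem:odd}
For any $x$ whose entries do not involve $\theta$, the polynomial $[z]_{M(x)}$
is nonzero. Its degree is $Cn/2+\deg_\theta\Pf A(x)$ if $\Pf A(x)\ne0$, and is
less than $Cn/2$ otherwise.
\end{lemma}

\begin{proof}
We have $[z]_{M(x)}=\Pf(J+\theta^CA(x))$, whose constant term is $1$. It differs
from $\theta^{Cn/2}\,\Pf A(x)$ by terms of degree at most $(n/2-1)(C+W)<Cn/2$.
\end{proof}

Our task is therefore to maximize the degree of $[z]_{M(x)}$. Fix finitely many
rank-two matrices as in the definition of the defect, multiply them by
$\theta^C$, and append the $n$ matrices $\eps_i\wedge z$. We denote the
resulting family by
$$\ell_e=a_e\wedge b_e\quad(e\in L),\qquad a_e,b_e\in\bL(\theta)^N,$$
and call its members the {\em hidden lines}. They occur only in the analysis.

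All fields below have the form $F=\bL'(\theta)$, and we write
$|f|=2^{\deg_\theta f}$, with $|0|=0$. Thus $|fg|=|f||g|$ and
$|f+g|\le\max\{|f|,|g|\}$. If $f$ is a polynomial over $F$ in further
indeterminates, then $|f|$ is the largest absolute value of its coefficients. In
particular, substituting expressions free of $\theta$ for these indeterminates
does not increase $|f|$.

\section{Algorithm Outline}
\label{sec:outline}

For a skew-symmetric matrix $A$ of order $N$, let $\Psi(A)$ be the vector with
entries
$$[\eps_i]_A\qquad\mbox{and}\qquad[\eps_i]_A\,[\eps_j,\eps_k,\eps_l]_A\quad(j<k<l).$$
It has at most $N^4$ entries. We abbreviate $\Psi(M(x))$ to $\Psi(x)$.

The algorithm keeps a set $X$ of sample points whose vectors $\Psi(x)$ are
linearly independent, and a polynomial curve through $X$. It examines the points
that differ from a point of the curve in at most $c+4$ coordinates. If the
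vector $\Psi$ of such a point is not a combination of the sample vectors with
coefficients of degree at most zero, the point enters $X$. When this no longer
happens, the algorithm returns the best point of $X$.

The analysis proceeds as follows. Section~\ref{sec:moves} shows that changing
the coefficient of one line acts on the other lines as a projective
transformation. Section~\ref{sec:stable} defines stability, our notion of local
optimality, and derives two inequalities (IN1) and (IN2) from it.
Section~\ref{sec:opt} shows that these inequalities imply global optimality.
Section~\ref{sec:search} describes the search and proves that it ends with a
stable matrix. Section~\ref{sec:complexity} completes the proofs of
Theorem~\ref{th:main} and Corollary~\ref{cor:rank}.

\section{Moves}
\label{sec:moves}

In this section and the next two, $A$ is any skew-symmetric matrix of odd order
$N$ over a field $F$ as above, and $z$, $a_e$, $b_e$ $(e\in L)$ are any vectors
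in $F^N$. We put $\ell_e=a_e\wedge b_e$ and $a_0=z$, where $0\notin L$. Brackets
without a subscript refer to $A$. We call these data a {\em configuration} if
$[a_e]\ne0$ for all $e\in L\cup\{0\}$. Let $V=\{v\mid[v]=0\}$.

\begin{lemma}\label{lem:form}
If $[z]\neq0$, there is a nondegenerate alternating form $\Omega$ on $V$ such that
$$[q,w_1,\dots,w_{2j}]=\Pf\bigl(\Omega(w_i,w_k)\bigr)_{i,k}$$
whenever $[q]=1$ and $w_1,\dots,w_{2j}\in V$.
\end{lemma}

\begin{proof}
Since $[z]\ne0$, the rank of $A$ is $N-1$. Write $A=\sum_i u_i\wedge v_i$ with
$N-1$ linearly independent vectors $u_i,v_i$. They span $V$. Let $\Omega$ be the
form for which they are a symplectic basis, with $\Omega(u_i,v_i)=1$. Both sides
of the formula are multilinear and alternating in the $w_i$, so it suffices to
take distinct basis vectors. By \eqref{eq:exp}, both sides are $1$ on a list of
pairs $u_i,v_i$, and both vanish on a set that is not a union of such pairs.
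\end{proof}

For a configuration, define
$$q_e=a_e/[a_e]\quad(e\in L\cup\{0\}),\qquad
p_e=[a_e]\,b_e-[b_e]\,a_e\quad(e\in L).$$
Then $[q_e]=1$, $p_e\in V$, and $\ell_e=q_e\wedge p_e$. A vector $q_e-q_f$ with
$e,f\in L\cup\{0\}$ is called a {\em difference}, and it lies in $V$. For
$e,f\in L$, put
$$s_{ef}=\Omega(p_e,p_f),\qquad \sigma_{ef}=s_{fe}\,(q_f-q_e).$$
Since $s_{ef}=[q_f,p_e,p_f]=-[p_e,a_f,b_f]$, we have
\begin{equation}\label{eq:s}
s_{ef}=[b_e]\,[a_e,a_f,b_f]-[a_e]\,[b_e,a_f,b_f].
\end{equation}
We write $s_{ef}(A')$ for the right-hand side evaluated at a matrix $A'$. Both
$[a_e]_{A'}$ and $s_{ef}(A')$ are linear forms in $\Psi(A')$ whose coefficients
depend only on the vectors $z$, $a_e$, $b_e$.

A {\em move} along $h\in L$ replaces $A$ by $A+y\ell_h$, where $y$ is a new
indeterminate. By the next lemma, we may instead keep $A$, and hence $V$ and
$\Omega$, and transform the vectors.

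\begin{lemma}\label{lem:move}
There is a linear map $T$ over $F(y)$ with $\det T=1$ and $T(A+y\ell_h)=A$. The
configuration formed by $A$ and the vectors $Tz$, $Ta_e$, $Tb_e$ has
\begin{equation}\label{eq:move}
[Ta_e]=\mu_e[a_e],\qquad
q'_e=q_h+\frac{q_e-q_h}{\mu_e},\qquad
p'_e=\mu_ep_e+y\,\sigma_{eh},
\end{equation}
where $\mu_e=1+y\,\eta_e$ and $\eta_e=\Omega(p_h,q_e-q_h)$. The first two
formulas hold also for $e=0$.
\end{lemma}

\begin{proof}
Let $\eta(v)=[v,q_h,p_h]$ and $Tv=v+y\,\eta(v)\,q_h$. As
$\eta(q_h)=\eta(p_h)=0$, we have $\det T=1$ and $T\ell_h=\ell_h$. By
Lemma~\ref{lem:form}, $\eta(w)=\Omega(p_h,w)$ for $w\in V$. In the symplectic
basis used above,
$$TA=A+y\,q_h\wedge\sum_i\bigl(\eta(u_i)v_i-\eta(v_i)u_i\bigr)
=A-y\,q_h\wedge p_h ,$$
which gives $T(A+y\ell_h)=A$.

Next, $\eta(q_e)=\eta(q_e-q_h)=\eta_e$. Hence $Tq_e=q_e+y\eta_eq_h$ and
$[Tq_e]=\mu_e$, and the first two formulas follow. Similarly,
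$Tp_e=p_e+ys_{he}q_h$ and $[Tp_e]=ys_{he}$. The vector $[a]b-[b]a$ depends only
on $a\wedge b$, and $T\ell_e=Tq_e\wedge Tp_e$. Therefore
$$p'_e=\mu_e(p_e+ys_{he}q_h)-ys_{he}(q_e+y\eta_eq_h)
=\mu_ep_e+ys_{he}(q_h-q_e). \qedhere$$
\end{proof}

\section{Stability}
\label{sec:stable}

For $j\in\{1,2\}$, a configuration is {\em $j$-stable} if the following hold for
every matrix $A'$ obtained from $A$ by $j$ moves.
\begin{description}
\item[(ST1)] $|[a_e]_{A'}|\le|[a_e]_A|$ for all $e\in L\cup\{0\}$.
\item[(ST2)] $|s_{ef}(A')|\le|s_{ef}(A)|$ for all $e,f\in L$.
\end{description}
Setting the new indeterminates to zero shows that equality then holds in both.
Consequently, a $2$-stable configuration is $1$-stable and remains $1$-stable
after one move. So the transformed configuration of Lemma~\ref{lem:move} is
$1$-stable as well, and its values $s'_{ef}$ satisfy $|s'_{ef}|=|s_{ef}|$.

\begin{lemma}\label{lem:one}
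In a $1$-stable configuration, for all $e,f,h\in L$ and every difference $d$,
\begin{align}
|\Omega(p_h,d)|&\le1, \label{eq:a}\\
|\Omega(\sigma_{eh},p_f)|&\le\max\{|s_{ef}|,|s_{hf}|\}. \label{eq:c}
\end{align}
Moreover, $|\mu_e|=1$ for every move and every $e\in L\cup\{0\}$.
\end{lemma}

\begin{proof}
Move along $h$. By (ST1) and \eqref{eq:move}, $|\mu_e|=1$, and so
$|\Omega(p_h,q_e-q_h)|=|\eta_e|\le1$ for all $e\in L\cup\{0\}$. Subtracting two
of these values gives \eqref{eq:a}. The coefficient of $y$ in
$s'_{ef}=\Omega(p'_e,p'_f)$ is
$$(\eta_e+\eta_f)s_{ef}+\Omega(\sigma_{eh},p_f)+\Omega(p_e,\sigma_{fh}).$$
By (ST2), its absolute value is at most $|s_{ef}|$. The first term is at most
$|s_{ef}|$ in absolute value, and the last is at most $|s_{hf}|$ by
\eqref{eq:a}. This proves \eqref{eq:c}.
\end{proof}

Applying this lemma after a move shows that the vectors $\sigma_{eg}$ obey the
same bounds as the vectors $p_e$. For a subset $\alpha$ of $L$ of size one or
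two, put $w_\alpha=p_e$ if $\alpha=\{e\}$, and $w_\alpha=\sigma_{eg}$ if
$\alpha=\{e,g\}$. The latter is well defined because $\sigma_{eg}=\sigma_{ge}$.

\begin{lemma}\label{lem:two}
A $2$-stable configuration satisfies the following for all such $\alpha,\beta$.
\begin{description}
\item[(IN1)] $|\Omega(w_\alpha,d)|\le1$ for every difference $d$.
\item[(IN2)] $|\Omega(w_\alpha,w_\beta)|\le\max\{|s_{ef}|\mid e\in\alpha,\ f\in\beta\}$.
\end{description}
\end{lemma}

\begin{proof}
Move along $h$, and apply Lemma~\ref{lem:one} to the transformed configuration.

For $f\in L\cup\{0\}$, inequality \eqref{eq:a} gives
$|\Omega(p'_e,q'_f-q'_h)|\le1$. By \eqref{eq:move} and $|\mu_f|=1$, this reads
$$|\Omega(\mu_ep_e+y\sigma_{eh},\,q_f-q_h)|\le1 .$$
The contribution of $p_e$ is at most $1$ by \eqref{eq:a}. Hence
$|\Omega(\sigma_{eh},q_f-q_h)|\le1$, and subtracting two of these values proves
(IN1) for $\alpha=\{e,h\}$. For a singleton, (IN1) is \eqref{eq:a}.

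If $\alpha$ or $\beta$ is a singleton, (IN2) follows from the definition of
$s_{ef}$ or from \eqref{eq:c}. Let $\alpha=\{e,g\}$ and $\beta=\{f,h\}$, and let
$\kappa$ be the right-hand side of (IN2). Since
$\mu_e-\mu_g=y\,\Omega(q_g-q_e,p_h)$, we obtain from \eqref{eq:move} that
\begin{equation}\label{eq:sigma}
s_{ge}\,\mu_e\,(q'_g-q'_e)
=\sigma_{eg}+\frac{y}{\mu_g}\,\Omega(\sigma_{eg},p_h)\,(q_g-q_h).
\end{equation}
Pair both sides with $p'_f=\mu_fp_f+y\sigma_{fh}$ under $\Omega$. The left-hand
side gives a value of the same absolute value as $\Omega(\sigma'_{eg},p'_f)$.
This is at most $\kappa$, by \eqref{eq:c} for the transformed configuration. The
second term on the right also gives at most $\kappa$, because
$|\Omega(\sigma_{eg},p_h)|\le\kappa$ by \eqref{eq:c} and
$|\Omega(q_g-q_h,p'_f)|\le1$ by (IN1). Therefore
$$|\mu_f\,\Omega(\sigma_{eg},p_f)+y\,\Omega(\sigma_{eg},\sigma_{fh})|\le\kappa .$$
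The first summand is at most $\kappa$ by \eqref{eq:c}, and hence so is the second.
\end{proof}

\section{Optimality}
\label{sec:opt}

We now show that if two moves cannot improve a configuration, then no number of
moves can improve $[z]$.

\begin{theorem}\label{th:opt}
For a $2$-stable configuration and indeterminates $y_e$ $(e\in L)$, the matrix
$A^*=A+\sum_{e\in L}y_e\ell_e$ satisfies $|[z]_{A^*}|=|[z]_A|$.
\end{theorem}

\begin{proof}
By \eqref{eq:exp},
$$[z]_{A^*}=[z]\sum_{S\subseteq L}\Delta_S\prod_{e\in S}y_e,\qquad
\Delta_S=\bigl[q_0,(q_e,p_e)_{e\in S}\bigr].$$
As $\Delta_\emptyset=1$, it suffices to prove $|\Delta_S|\le1$ for every
nonempty $S$.

Let $\mathcal T$ be a spanning tree of the complete graph on $S$ of maximum
weight with respect to $|s_{ef}|$. Choose a real number $\delta>0$ that is
smaller than every nonzero $|s_{ef}|$ and satisfies $\delta|\Omega(d,d')|\le1$
for all differences $d,d'$. The vertices and the edges of $\mathcal T$ are both
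called {\em members}. We give each member a vector and a scale:
\begin{align*}
v_e&=p_e, & \rho_e&=1 && \mbox{for a vertex $e$},\\
v_\alpha&=q_g-q_e, & \rho_\alpha&=\max\{|s_{eg}|,\delta\}
&& \mbox{for an edge $\alpha=\{e,g\}$, oriented arbitrarily}.
\end{align*}
By (IN1) and the choice of $\delta$, every member $\alpha$ and every difference
$d$ satisfy
\begin{equation}\label{eq:unit}
\rho_\alpha\,|\Omega(v_\alpha,d)|\le1 .
\end{equation}
For distinct members $\alpha,\beta$, let $\rho(\alpha,\beta)$ be the least scale
of an edge in the smallest subtree of $\mathcal T$ containing both.

\begin{claim}\label{cl:pair}
Distinct members satisfy
$\rho_\alpha\rho_\beta\,|\Omega(v_\alpha,v_\beta)|\le\rho(\alpha,\beta)$.
\end{claim}

\begin{proof}
If $\beta$ is an edge with $\rho_\beta=\rho(\alpha,\beta)$, apply
\eqref{eq:unit} with $d=v_\beta$. The same works with $\alpha$ and $\beta$
exchanged. Otherwise neither is an edge of scale $\delta$, so the left-hand side
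equals $|\Omega(w_\alpha,w_\beta)|$. In addition, the least scale is attained by
an edge $\gamma$ whose removal separates $\alpha$ from $\beta$. Since
$\mathcal T$ has maximum weight, $|s_{ef}|\le\rho_\gamma$ for all $e\in\alpha$
and $f\in\beta$. The claim follows from (IN2).
\end{proof}

Fix $r\in S$ and put $v_*=q_r-q_0$. Subtracting $q_0$ from $q_r$, and from every
other $q_e$ the vector of its parent in the tree rooted at $r$, does not change
the bracket $\Delta_S$. By Lemma~\ref{lem:form}, $\Delta_S$ is therefore, up to
sign, the Pfaffian of the Gram matrix under $\Omega$ of $v_*$ and the $2|S|-1$
vectors $v_\alpha$.

Consider one term of this Pfaffian. It matches $v_*$ with one member and splits
the other members into a set $P$ of $|S|-1$ pairs. By \eqref{eq:unit} and
Claim~\ref{cl:pair}, its absolute value is at most
\begin{equation}\label{eq:term}
\prod_{\{\alpha,\beta\}\in P}\rho(\alpha,\beta)\ \Big/
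\prod_{\gamma\in E(\mathcal T)}\rho_\gamma .
\end{equation}
For $t>0$, call the components of the forest of edges of scale at least $t$ the
{\em blossoms} at level $t$. A blossom with $j$ vertices has $j-1$ edges. It
thus has $2j-1$ members and contains at most $j-1$ pairs of $P$. Every pair with
$\rho(\alpha,\beta)\ge t$ lies in a blossom at level $t$. Hence, for every $t$,
the numerator of \eqref{eq:term} has at most as many factors of size at least
$t$ as the denominator. Both have $|S|-1$ factors, so comparing them in sorted
order shows that \eqref{eq:term} is at most $1$. Thus $|\Delta_S|\le1$.
\end{proof}

\section{Finding a Stable Matrix}
\label{sec:search}

We return to the matrix $M(x)$ and the hidden lines of
Section~\ref{sec:problem}. The entries of $\Psi(x)$ are polynomials of total
degree at most $n$ in $x$ and of degree at most $D=n(C+W)$ in $\theta$. Fix a
set $\Gamma=\{\tau_0,\tau_1,\dots\}$ of $N^5$ elements of $\K$, with $\tau_0=0$.

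\begin{description}
\item[Procedure] $\Search$
\item[Step 0:] Set $X:=\{0\}\subseteq\K^{m+n}$.
\item[Step 1:] Write $X=\{x^0,\dots,x^{k-1}\}$. Compute the polynomial map
$\phi$ of degree less than $k$ with $\phi(\tau_i)=x^i$ for $i<k$.
\item[Step 2:] For each $\tau\in\Gamma$ and each $u\in\Gamma^{m+n}$ with at most
$c+4$ nonzero entries, put $x:=\phi(\tau)+u$ and do the following.
\begin{description}
\item[(2-1)] If $\Psi(x)$ is not in the $\K(\theta)$-span of the vectors
$\Psi(x^i)$, add $x$ to $X$ and go to Step 1.
\item[(2-2)] Otherwise write $\Psi(x)=\sum_i\lambda_i\Psi(x^i)$. If
$\deg_\theta\lambda_i>0$ for some $i$, replace one such $x^i$ by $x$ and go to
Step 1.
\end{description}
\item[Step 3:] Return $X$.
\end{description}

\begin{lemma}\label{lem:iter}
Throughout $\Search$ we have $|X|\le N^4$, and $X$ is updated at most
$N^4(N^4D+1)$ times.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:odd}, $\Psi(0)\ne0$. Both updates keep the vectors $\Psi(x^i)$
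linearly independent, so $|X|\le N^4$. While $|X|=k$ stays fixed, follow one
nonzero $k\times k$ minor of the matrix with these columns. It is a polynomial
in $\theta$ of degree between $0$ and $kD$. Each replacement multiplies it by
$\lambda_i$, which raises its degree by at least one.
\end{proof}

Let $X$ and $\phi$ be as at termination. Choose $I\subseteq\{1,\dots,m\}$ with
$|I|\le c$ such that the matrices $\theta^CA_i$ $(i\in I)$ and the hidden lines
span, over $\bL$, all the coefficient matrices of $x_1,\dots,x_{m+n}$ in $M(x)$.
With indeterminates $\tau$ and $\xi_i$ $(i\in I)$, put
$$\hat M=M(\phi(\tau))+\sum_{i\in I}\xi_i\,\theta^CA_i .$$

\begin{lemma}\label{lem:forms}
Let $M'$ be obtained from $\hat M$ by at most two moves along hidden lines.
Every linear form $f$ with coefficients in $\bL(\theta)$ satisfies
$$|f(\Psi(M'))|=\max_{x\in X}|f(\Psi(x))| .$$
\end{lemma}

\begin{proof}
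Each $\Psi(x)$ with $x\in X$ is obtained from $\Psi(M')$ by substituting
constants for the indeterminates other than $\theta$. This proves ``$\ge$''.

For the converse, let $\mathcal M$ be the set of combinations of the vectors
$\Psi(x)$, $x\in X$, with coefficients in $\K(\theta)$ of degree at most zero.
It is a vector space over $\K$, and it contains $\Psi(x)$ for every point $x$
examined in the last pass through Step 2. Expand
$$\Psi(\phi(\tau)+u)=\sum_{j,\omega}\Psi_{j\omega}\,\tau^ju^\omega$$
in the indeterminates $\tau$ and $u$, where $\omega$ ranges over exponent
vectors. The degree in each indeterminate is at most $nN^4<|\Gamma|$. Set all
but $c+4$ coordinates of $u$ to zero and interpolate over $\Gamma$. This shows
that $\Psi_{j\omega}\in\mathcal M$ whenever $\omega$ has at most $c+4$ nonzero
entries.

We may assume $M'=\hat M+y\ell_g+y'\ell_h$. Each hidden line is an
$\bL$-combination of the coefficient matrices of $M(x)$. Thus
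$M'=M(\phi(\tau)+u)$, where $u_i$ is a linear form in $y,y'$ over $\bL$ for
$i\notin I$, and is $\xi_i$ plus such a form for $i\in I$. If $\omega$ has more
than $c+4$ nonzero entries, at least five of them lie outside $I$. Then every
monomial of $u^\omega$ has degree at least five in $(y,y')$.

On the other hand, \eqref{eq:exp} shows that every bracket of $M'$ has degree at
most two in $(y,y')$, so $\Psi(M')$ has degree at most four. The terms just
described therefore contribute to no coefficient of $\Psi(M')$ of degree at most
four, and there are no other coefficients. Hence $\Psi(M')$ is a combination of
elements of $\mathcal M$ with coefficients in $\bL[\tau,\xi,y,y']$. These
coefficients are free of $\theta$, which proves ``$\le$''.
\end{proof}

\begin{lemma}\label{lem:stable}
The matrix $\hat M$, the vector $z$, and the hidden lines form a $2$-stable
configuration.
\end{lemma}

\begin{proof}
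The quantities $[a_e]$, $[z]$, and \eqref{eq:s} are linear forms in $\Psi$ with
coefficients in $\bL(\theta)$. So Lemma~\ref{lem:forms} gives (ST1) and (ST2).
By Lemma~\ref{lem:odd}, $[z]_{\hat M}\ne0$. It remains to show that
$[a_e]_{\hat M}\ne0$ for $e\in L$.

Suppose that $[a_e]_{\hat M}=0$, so that $a_e\in V$. By (ST1) for the move along
$\eps_i\wedge z$, we have $[a_e,\eps_i,z]_{\hat M}=0$ for $i=1,\dots,n$. By
Lemma~\ref{lem:form}, $a_e$ is then orthogonal under $\Omega$ to all the vectors
$\eps_i-[\eps_i]\,z/[z]$. These vectors span $V$ and $\Omega$ is nondegenerate,
so $a_e=0$. This contradicts $\ell_e\ne0$.
\end{proof}

\section{Algorithm Description and Complexity}
\label{sec:complexity}

The complete algorithm is as follows.

\begin{description}
\item[Algorithm] {\sf Maximum-Degree Pfaffian}
\item[Step 1:] Construct $M(x)$ as in Section~\ref{sec:problem}.
\item[Step 2:] Apply $\Search$ to obtain $X$.
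\item[Step 3:] Choose $x^*\in X$ maximizing $\deg_\theta[z]_{M(x^*)}$, and
return its first $m$ coordinates.
\end{description}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $M^*=\hat M+\sum_{e\in L}y_e\ell_e$. By the choice of $I$, the matrix $M(x)$
with indeterminates $x$ is obtained from $M^*$ by setting $\tau=0$ and
substituting affine functions of $x$ over $\bL$ for the $\xi_i$ and $y_e$. Hence
$$|[z]_{M(x)}|\le|[z]_{M^*}|=|[z]_{\hat M}|=|[z]_{M(x^*)}|\le|[z]_{M(x)}| .$$
The first equality follows from Lemma~\ref{lem:stable} and
Theorem~\ref{th:opt}, and the second from Lemma~\ref{lem:forms}. By
Lemma~\ref{lem:odd}, the output is correct. In particular, $\Pf A(x^*)=0$ only
if $\Pf A(x)$ vanishes identically.

Lemma~\ref{lem:iter} bounds the number of passes through Step 2 of $\Search$ by
a polynomial in $n$ and $W$. One pass examines at most $(m+n)^{c+4}N^{5(c+5)}$
points. For each point we compute $O(N^3)$ Pfaffians over $\K[\theta]$, for
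which a polynomial division-free algorithm is known~\cite{MSV04}. We then solve
one linear system with at most $N^4$ rows and columns and polynomial entries of
degree at most $D$. This gives the stated number of operations.

For $\K=\mathbb Q$, take $\tau_i=i$. The Lagrange polynomials for the nodes
$0,\dots,k-1$ take integer values of polynomial length on $\Gamma$. Every new
point is thus an integer vector, and its entries are longer than those of the
current points of $X$ by at most a polynomial number of bits. Since there are
polynomially many updates, all points have polynomial length. The Pfaffians and
the linear systems can then be handled with polynomial bit complexity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
Let $A(x)=\sum_ix_iA_i$ with constant matrices $A_i$. Adding a zero row and
column if necessary, we may assume that $n$ is even. Apply
Theorem~\ref{th:main} to $\theta A(x)+Y$, where
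$Y=\sum_{i<j}y_{ij}\,\eps_i\wedge\eps_j$ has new variables $y_{ij}$. This does
not increase the defect. By \eqref{eq:exp},
$$\Pf(\theta A(x)+Y)=\sum_{|U|\ \mathrm{even}}\pm\,\theta^{|U|/2}\;
\Pf A(x)[U]\;\Pf Y[\{1,\dots,n\}\setminus U].$$
The rank of a skew-symmetric matrix is the largest order of a nonsingular
principal submatrix. So the degree of this Pfaffian is at most
$\frac12\rank A(x)$ for all $x$ and $Y$, with equality when the $y_{ij}$ are
indeterminates. The point returned by the algorithm therefore gives a matrix of
maximum rank. Over a finite field with fewer than $(n+1)^5$ elements, we first
find a sufficiently large extension by exhaustive search, and the returned
matrix has entries in that extension.
\end{proof}

\end{document}
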